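\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CW}{\mathcal W}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\bw}{\boldsymbol w}
\renewcommand{\Im}{\operatorname{Im}}

\title{The subcritical dynamical sine-Gordon model:\\ a proof by bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}

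\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Chandra, Hairer and Shen
that the renormalised approximations to the dynamical sine-Gordon equation on the
two-dimensional torus converge for every $\beta^2<8\pi$. The proof uses neither
regularity structures nor Feynman diagrams, and the Wick constant is the only
renormalisation that appears in it. We expand the solution in powers of the
coupling constant and bound each coefficient in terms of the previous ones by
cutting the time interval in two. The argument also shows that the limit is
global in time, and it allows rougher initial data.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this article is the \emph{sine-Gordon} equation
\begin{equation}\label{e:model}
\partial_t u=\tfrac12\Delta u+\sin(\beta u)+\zeta
\end{equation}
on $\R_+\times\T^2$, driven by a space-time white noise $\zeta$. Its solution is
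expected to look like a logarithmically correlated Gaussian field, so the
nonlinearity has to be renormalised. The equation is subcritical when
\[
\theta:=1-\frac{\beta^2}{8\pi}>0 .
\]

Hairer and Shen \cite{HS} constructed local solutions for $\beta^2<16\pi/3$, and
Chandra, Hairer and Shen \cite{CHS} reached every $\beta^2<8\pi$. The latter
proof rests on the analytic and algebraic theory of regularity structures
\cite{Hai,BHZ,BCCH}. Its core is a bound on the moments of a renormalised model.
These moments are sums of diagrams indexed by forests of divergent subtrees and
by sets of cuts, and they are estimated by adapting the multiscale analysis of
\cite{CH}. To our knowledge this is the only existing proof in the full range.

Here is how the present argument differs. Given the noise up to time $t-\ell$,
the Wick-ordered sine of the Gaussian field at time $t$ has conditional mean of
size $\ell^{\theta-1}$, which is integrable exactly when $\theta>0$. We show that
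essentially the same decay holds for \emph{every} local functional that shares
the symmetries of the equation, whatever its internal structure. Split the
functional according to its total charge. The charged components decay because of
a Gaussian identity. The neutral component has mean zero when the background
field is odd about the point of observation, and a smooth field is constant plus
odd up to a second order error.

Now expand the solution on a time interval in powers of a coupling constant. The
coefficient of order $n$ is the sum of the corresponding coefficients for the two
halves of the interval, plus a defect that only involves lower orders. The defect
is small by induction, and the decay just described allows us to sum it over all
dyadic subintervals. We never look inside a coefficient, so subdivergences do not
have to be identified. A second bisection shows that the expansion converges. The
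background enters the bounds only through its second derivatives, and this rules
out blow-up.

Several ingredients come from earlier work. That charge and parity are the
relevant cancellations was understood in \cite{HS,CHS}. The splitting into
charged and neutral parts, with a complex translation for the former, belongs to
the renormalisation group analysis of the static model by Dimock and Hurd
\cite{DH}; complex translations go back to \cite{MS}. Related symmetry arguments
appear in the recent works \cite{Mey,BRV,Rad} on the static model. The use of
independence to put the past into a deterministic background follows Bringmann
and Cao \cite{BC}. Section~\ref{s:sewing} is a version of L\^e's stochastic
sewing lemma \cite{Le}, applied to stochastic heat equations in \cite{ABLM}, with
an extra gain from decorrelation in space. Proposition~\ref{p:sum} is modelled on
Davie's treatment of rough differential equations \cite{Dav}, and the general
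outlook is close to that of Kupiainen \cite{Kup} and Duch \cite{Duc}. Global
existence was proved slightly above $4\pi$ in \cite{CFW} and below $6\pi$ in
\cite{BC}, and a priori bounds in the whole subcritical regime are obtained in
\cite{ES}, so we claim no priority for the absence of blow-up. None of these
results is used below. Unlike \cite{CHS}, we do not construct a model or a
pathwise continuous solution map.

The rest of this section states the main result and fixes notation. In
Section~\ref{s:expansion} we set up the expansion, state the moment bounds
(Theorem~\ref{t:moments}), and deduce the main result from them.
Sections~\ref{s:charge}--\ref{s:moments} prove the moment bounds. The appendix
collects some elementary Gaussian estimates.

\subsection{Main result}

We adopt the setting of \cite{CHS}. Let $\rho$ be a smooth function on $\R^3$,
supported in the unit ball, with integral $1$ and $\rho(t,x)=\rho(t,-x)$. Put
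$\rho_\eps(t,x)=\eps^{-4}\rho(\eps^{-2}t,\eps^{-1}x)$ and
$\zeta_\eps=\rho_\eps*\zeta$. Let $K$ be a compactly supported kernel that
vanishes for $t<0$, is smooth away from the origin, and coincides near the origin
with the heat kernel of $\frac12\Delta$. Define
\[
\Phi_\eps=K*\zeta_\eps,\qquad
C_\eps=\exp\Big(\frac{\beta^2}2\E\,\Phi_\eps(0,0)^2\Big).
\]
Let $u_\eps$ be the solution to
\[
\partial_tu_\eps=\tfrac12\Delta u_\eps+C_\eps\sin(\beta u_\eps)+\zeta_\eps,
\qquad u_\eps(0)=u_0,
\]
and set $v_\eps=u_\eps-\Phi_\eps$. We write $\CC^\eta$ for the closure of the
smooth functions on $\T^2$ in the H\"older--Besov norm of exponent $\eta$.

\begin{theorem}\label{t:main}
Let $\beta^2\in(0,8\pi)$, $\bar\beta\in(\frac{\beta^2}{4\pi},2)$ and
$u_0\in\CC^\eta$ with $\eta\in(\frac{\beta^2}{4\pi}-2,0)$. There is a process
$v$, defined for all positive times and not depending on $\rho$, such that for
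every $T>0$ one has $v_\eps\to v$ in probability in
\[
\CC([0,T],\CC^\eta)\cap\CC((0,T],\CC^{2-\bar\beta}).
\]
\end{theorem}

This contains \cite[Theorem~1.1]{CHS}, which assumes the stronger condition
$\eta\in(\frac{\bar\beta}2-1,0)$ and gives convergence up to a blow-up time
$\tau$. Here $\tau=\infty$.

\subsection{Preliminary notation}

We take $\T^2=\R^2/\mathbf Z^2$; the side length plays no role. We fix $T$ and
an exponent $\gamma\in(-\eta/2,\theta)$, which is possible since $\eta>-2\theta$,
and set
\[
e_n=\gamma+n(\theta-\gamma),\qquad\text{so that}\qquad e_n\ge e_1=\theta .
\]
Implicit constants may depend on these parameters, on the order $n$ and on the
moment $p$, but never on $\eps\in(0,\frac14]$ unless we say so.

The heat semigroup on $\T^2$ and its kernel are both denoted by $P_t$. We write
$|\cdot|_\infty$ for supremum norms and $\|\cdot\|_p$ for the norm of
$L^p(\Omega)$, with $p\ge2$. Let $\CF_t$ be generated by the noise before time
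$t$, and let $\E_t=\E(\,\cdot\mid\CF_t)$. Burkholder's inequality is used in the
form $\|\sum_iY_i\|_p^2\lesssim\sum_i\|Y_i\|_p^2$ for martingale differences
$Y_i$.

All intervals $I=[s_I,t_I]$ lie in $[0,T+1]$ and have length $|I|\le1$. The left
and right halves of $I$ are $I_-$ and $I_+$. The \emph{dyadic subintervals} of
$I$ are $I$ itself and those obtained from it by repeated bisection. For
functions on $I\times\T^2$ we set
\[
d_I(u,u')=\big\|\,1\wedge|u-u'|\,\big\|_{L^3(I\times\T^2)}\le1 .
\]
By H\"older's inequality and $\|P_\tau\|_{L^{3/2}}\lesssim\tau^{-1/3}$,
\begin{equation}\label{e:L3}
\int_I\big|P_{t_I-r}\big(1\wedge|u-u'|(r)\big)\big|_\infty\,dr\lesssim d_I(u,u').
\end{equation}

\section{The sine-Gordon expansion}\label{s:expansion}

\subsection{The coefficients}

Let $I=[s,t]$, and let $u$ be a complex function on $I\times\T^2$ with bounded
imaginary part. The equation
\begin{equation}\label{e:w}
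w(r)=\lambda\int_s^rP_{r-r'}\sin\big(\beta(u+w)(r')\big)\,dr',\qquad r\in I,
\end{equation}
has a unique solution in formal power series in $\lambda$. We write
$w(t)=\sum_{n\ge1}\lambda^nV^n_I(u)$. Thus
\begin{equation}\label{e:rec}
V^n_{I}(u)=\sum_{k\ge0}\frac{\beta^k}{k!}\sum_{n_1+\dots+n_k=n-1}\int_s^t
P_{t-r}\Big(\sin^{(k)}(\beta u(r))\prod_{i=1}^kV^{n_i}_{[s,r]}(u)\Big)dr .
\end{equation}
Let $\iota_x(t,y)=(t,2x-y)$ be the reflection in the point $x$.

\begin{definition}\label{d:functional}
An \emph{$n$-point functional} on $I$ is a map of the form
\begin{equation}\label{e:rep}
F(u)(x)=\sum_{\sigma\in\{\pm1\}^n}\int_{(I\times\T^2)^n}
\exp\Big(i\beta\sum_{j=1}^n\sigma_ju(z_j)\Big)\,\mu_{x,\sigma}(dz),
\qquad z_j=(t_j,x_j),
\end{equation}
where the $\mu_{x,\sigma}$ are deterministic complex measures such that
\begin{equation}\label{e:tail}
|\mu_{x,\sigma}|\big(\max\nolimits_j|x_j-x|\ge R\big)\le C|I|^ne^{-R^2/(C|I|)}
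\qquad\text{for all }R\ge0,
\end{equation}
and which has the symmetries
\begin{equation}\label{e:sym}
F(-u)=-F(u),\qquad F(u\circ\iota_x)(x)=F(u)(x).
\end{equation}
\end{definition}

If the $F_J$ are $n$-point functionals on non-overlapping subintervals $J$ of
$I$, then $\sum_JP_{t_I-t_J}F_J$ is an $n$-point functional on $I$.

\begin{lemma}\label{l:V}
The map $V^n_I$ is an $n$-point functional on $I$, with a constant that does not
depend on $I$. Moreover $|\nabla V_I^n(u)|_\infty\lesssim e^{n\beta|\Im u|_\infty}$,
and $|V^n_I(u)-V^n_I(u')|_\infty\lesssim d_I(u,u')$ for real $u,u'$.
\end{lemma}

\begin{proof}
Use induction and \eqref{e:rec}. Each step adds one point, one time integral and
one heat kernel, which gives \eqref{e:rep} and \eqref{e:tail}. The symmetries
hold because the sine is odd and the heat kernel is even. The last two bounds
follow from $\|\nabla P_\tau\|_{L^1}\lesssim\tau^{-1/2}$ and from \eqref{e:L3}.
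\end{proof}

Let $r$ be the midpoint of $I$. Restarting \eqref{e:w} at time $r$ shows that
$V_I=\sum_n\lambda^nV_I^n$ satisfies
\begin{equation}\label{e:flow}
V_I(u)=P_{t-r}V_{I_-}(u)+V_{I_+}\big(u+P_{\cdot-r}V_{I_-}(u)\big).
\end{equation}
Hence the \emph{defect} $U^n_I:=V^n_I-P_{t-r}V^n_{I_-}-V^n_{I_+}$, which is again
an $n$-point functional, is given by
\begin{equation}\label{e:defect}
U^n_I(u)=\sum_{k\ge1}\frac1{k!}\sum_{n_0+\dots+n_k=n}
D^kV^{n_0}_{I_+}(u)\big[P_{\cdot-r}V^{n_1}_{I_-}(u),\dots,P_{\cdot-r}V^{n_k}_{I_-}(u)\big].
\end{equation}
Here $D$ is the derivative in $u$ and all the $n_i$ are at least $1$. In
particular $U^1_I=0$, and only orders below $n$ occur on the right.

\subsection{Backgrounds and main estimates}

A \emph{causal mollifier} is a smooth function $\varrho$ supported in
$[0,2]\times\{|x|\le1\}$, even in $x$, with integral $1$. Our constants depend on
$\varrho$ only through a bound on finitely many of its derivatives. Let
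$G=P*\varrho_\eps$ be the mollified heat kernel, which vanishes at negative
times, and define the smooth Gaussian fields
\[
X_{s,r}(t,x)=\int_s^r\!\!\int_{\T^2}G(t-t',x-y)\,\zeta(dt'\,dy),
\qquad X_s=X_{s,\infty}.
\]
Then $X_s=X_{s,r}+X_r$, where $X_{s,r}$ is $\CF_r$-measurable and $X_r$ is
independent of $\CF_r$. Also $X_s(t)$ is $\CF_t$-measurable. Put
\[
c(\tau)=\exp\Big(\frac{\beta^2}2\int_\tau^1\|G(\tau')\|_{L^2}^2\,d\tau'\Big),
\qquad c=c(0).
\]
By Lemma~\ref{l:gauss} one has $c(\tau)\asymp(\tau+\eps^2)^{\theta-1}$.

A \emph{background} on $I=[s,t]$ is a complex function $\phi$ on
$(s,t]\times\T^2$, of class $C^1$ in time and $C^2$ in space, for which
\[
[\phi]_I=\sup_{r\in(s,t]}(r-s)^{1+\gamma}
\big(|\partial_r\phi(r)|_\infty+|\nabla^2\phi(r)|_\infty\big),
\qquad
\CN_I(\phi)=(1+[\phi]_I)\,e^{|\Im\phi|_\infty}
\]
are finite. These quantities do not increase when $\phi$ is restricted to a
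subinterval. With $\|\psi\|_I=|\psi|_\infty+[\psi]_I$ we have
\begin{equation}\label{e:norms}
\CN_I(\phi+\psi)\le e^{\|\psi\|_I}\CN_I(\phi),\qquad
\|P_{\cdot-s}f\|_I\lesssim|f|_\infty .
\end{equation}
The objects that we shall estimate are
\[
W^n_I(\phi)=c^n\,V^n_I(\phi+X_{s_I}).
\]
The random map $W^n_I$ is independent of $\CF_{s_I}$. A bound for deterministic
backgrounds therefore applies, conditionally on $\CF_{s_I}$, to
$\CF_{s_I}$-measurable ones. A bar indicates that an object is built from a
second causal mollifier $\bar\varrho$, at a scale $\bar\eps$.

\begin{theorem}\label{t:moments}
For every $n\ge1$ there is $\delta_n>0$ with the following property. For all $p$
and $\kappa>0$ there is $m$ such that
\begin{align}
\big\|\,|W^n_I(\phi)|_\infty\big\|_p&\lesssim\CN_I(\phi)^m\,|I|^{e_n-\kappa},
\label{e:mom1}\\
\big\|\,|W^n_I(\phi)-\bar W^n_I(\phi)|_\infty\big\|_p&\lesssim
\CN_I(\phi)^m\,\bar\eps^{\,\delta_n},\label{e:mom2}
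\end{align}
uniformly over intervals $I$, backgrounds $\phi$, and $\eps\le\bar\eps\le\frac14$.
\end{theorem}

The proof is completed in Section~\ref{s:moments}. Since backgrounds are complex,
bounds on derivatives come for free. Suppose that $F$ is entire in $\phi$ and
that $\|F(\phi)\|\le B\,\CN_I(\phi)^m$ for all $\phi$, in some norm. Cauchy's
formula on the polydisc of radii $R/(k\|\psi_i\|_I)$, together with
\eqref{e:norms} and $k^k\le e^kk!$, gives for every $R>0$
\begin{equation}\label{e:cauchy}
\big\|D^kF(\phi)[\psi_1,\dots,\psi_k]\big\|\le
B\,\CN_I(\phi)^m\,e^{mR}\,k!\,(e/R)^k\prod_{i}\|\psi_i\|_I .
\end{equation}

\subsection{Summing the expansion}

Fix $\Lambda>0$ and $\alpha\in(\gamma,\theta)$. Put $\nu=(\theta-\gamma)/2$ and
choose an integer $n_*\ge4/\nu$. For a formal series $f=\sum_j\lambda^jf_j$ of
bounded functions, let $|f|_\Lambda=\sum_j\Lambda^j|f_j|_\infty$. This is a
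Banach algebra norm. A \emph{formal background} on $I=[s,t]$ is a series
$\bphi=\phi+\sum_{j\ge1}\lambda^j\psi_j$, where $\phi$ is a real background. Its
\emph{size} is $[\phi]_I+\sum_j\Lambda^j\|\psi_j\|_I$.

We define $W^n_I(\bphi)$ by Taylor expansion around $\phi$. If $\bphi$ has size
at most $3$, then, uniformly in $k\ge0$,
\begin{equation}\label{e:subst}
\Big\|\,\big|D^kW^n_I(\bphi)[P_{\cdot-s}f_1,\dots,P_{\cdot-s}f_k]\big|_\Lambda\Big\|_p
\lesssim k!\,|I|^{e_n-\kappa}\prod_i|f_i|_\Lambda .
\end{equation}
Indeed, apply \eqref{e:mom1} and \eqref{e:cauchy} to each term of the Taylor
series, and note that $\sum_j\frac{(k+j)!}{j!}(Ce/R)^k(3e/R)^j\le2\,k!$ when $R$
is large enough.

Let $\bw$ be the formal solution to \eqref{e:w} with $u=\bphi+X_s$ and with the
prefactor $\lambda$ replaced by $c\lambda$. Its final value is
$\CW_I(\bphi)=\sum_n\lambda^nW^n_I(\bphi)$. We split this as
$\CW_I=\CW_I^*+\CR_I$, where $\CW^*_I$ contains the terms with $n\le n_*$.

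\begin{proposition}\label{p:sum}
There is $h_0>0$, not depending on $\eps$, such that the following holds. If
$h=|I|\le h_0$ and $\bphi$ has size at most $2-h^{\gamma/4}$, then with
probability at least $1-h^2$,
\begin{equation}\label{e:good}
|\CR_I(\bphi)|_\Lambda\le h^2,\qquad
|\bw(t_J)-P_{|J|}\bw(s_J)|_\Lambda\le|J|^\alpha\quad\text{for all dyadic }J\subset I .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eps$. We first show that \eqref{e:good} holds surely if $h$ is small enough
\emph{depending on $\eps$}. Replace the prefactor $c\lambda$ by $cz$ with
$z\in\mathbf C$. Since $\phi+X_s$ is real, there is $a=a(\beta)>0$ such that, for
$|z|ch\le a$, Picard iteration yields a solution in the unit ball of our Banach
algebra, holomorphic in $z$. By Cauchy's formula its $n$-th Taylor coefficient,
whose final value is $W^n_I(\bphi)$, has norm at most $(ch/a)^n$. So for small
$h$ the nonlinearity is bounded, and the two quantities in \eqref{e:good} are
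$O(h^{n_*+1})$ and $O(|J|)$, with constants depending on $\eps$. This suffices.

It remains to pass from length $h$ to length $2h$, for all $h$ below a threshold
that does not depend on $\eps$. Let $I=[s,t]$ have length $2h$ and midpoint $r$,
and abbreviate $\CW_-=\CW_{I_-}(\bphi)$, and likewise $\CW_-^*$ and $\CR_-$. By
the induction hypothesis, \eqref{e:good} holds for $I_-$ outside an event of
probability $h^2$. By Lemma~\ref{l:gauss}(ii), \eqref{e:subst} and Markov's
inequality, outside an event of probability $O(h^3)$ we also have
\[
[X_{s,r}]_{I_+}\le h^{\gamma/2},\qquad
|W^n_{I_-}(\bphi)|_\Lambda\le h^{n\nu}\quad(n\le n_*).
\]
We condition on $\CF_r$ and assume that all of this holds. Set
\[
\bphi'=\bphi+X_{s,r},\qquad\bphi_+=\bphi'+P_{\cdot-r}\CW_- .
\]
The size of $\bphi_+$ on $I_+$ is at most
$2-(2h)^{\gamma/4}+h^{\gamma/2}+Ch^\alpha\le2-h^{\gamma/4}$. Hence \eqref{e:good}
holds for $I_+$ and $\bphi_+$ outside a further event of probability $h^2$. By
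\eqref{e:flow},
\[
\CR_I(\bphi)=P_h\CR_-+\CR_{I_+}(\bphi_+)+\CE_1+\CE_2,
\]
where
\begin{align*}
\CE_1&=\CW^*_{I_+}(\bphi_+)-\CW^*_{I_+}(\bphi_+-P_{\cdot-r}\CR_-),\\
\CE_2&=P_h\CW^*_-+\CW^*_{I_+}(\bphi'+P_{\cdot-r}\CW^*_-)-\CW^*_I(\bphi).
\end{align*}
By \eqref{e:subst} with $k=1$, the conditional $L^p$ norm of $|\CE_1|_\Lambda$ is
$O(h^{2+\nu})$. In $\CE_2$, expand the middle term around $\bphi'$. By
\eqref{e:defect}, what remains is the sum of the terms
\[
\frac{\lambda^{n}}{k!}\,D^kW^{n_0}_{I_+}(\bphi')
\big[P_{\cdot-r}W^{n_1}_{I_-}(\bphi),\dots,P_{\cdot-r}W^{n_k}_{I_-}(\bphi)\big],
\qquad n_i\le n_*,\quad n=\sum_{i=0}^kn_i>n_* .
\]
There are at most $2^n$ of them for each $n$, and \eqref{e:subst} bounds each by
$C(\Lambda h^\nu)^n$. So the conditional $L^p$ norm of $|\CE_2|_\Lambda$ is
$O(h^4)$.

Thus $|\CE_1|_\Lambda$ and $|\CE_2|_\Lambda$ are at most $h^2$ outside an event
of probability $O(h^3)$, and then $|\CR_I(\bphi)|_\Lambda\le4h^2$. Finally, since
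$e_n\ge\theta>\alpha$, \eqref{e:subst} gives
$|\CW_I^*(\bphi)|_\Lambda\le\frac12(2h)^\alpha$ outside an event of probability
$O(h^3)$. This yields the second bound in \eqref{e:good} for $J=I$, and all other
$J$ are covered by the two halves. The total probability discarded is
$2h^2+O(h^3)\le(2h)^2$.
\end{proof}

Any subinterval of $I$ is, up to its endpoints, a union of dyadic ones with at
most two of each length, and the coefficients of $\bw$ are continuous. So
\eqref{e:good} implies
\begin{equation}\label{e:chain}
|\bw(r)-P_{r-r'}\bw(r')|_\Lambda\lesssim(r-r')^\alpha
\qquad\text{for all }r'\le r\text{ in }I .
\end{equation}
In particular the series $\bw$ converges uniformly for $|\lambda|<\Lambda$. When
$\bphi=\phi$ and $\lambda$ is real, its sum is the unique solution to \eqref{e:w}
with $u=\phi+X_s$ and prefactor $c\lambda$.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{t:main}]
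\emph{Step 1: reduction.} Write $u_\eps=\Psi_\eps+w_\eps$, where
$\Psi_\eps(t)=P_tu_0+\int_0^tP_{t-r}\zeta_\eps(r)\,dr$. Then
\[
v_\eps(t)=w_\eps(t)+P_t\big(u_0-\Phi_\eps(0)\big)-\int_0^tP_{t-r}R_\eps(r)\,dr,
\qquad R_\eps=(\partial_t-\tfrac12\Delta)\Phi_\eps-\zeta_\eps .
\]
The field $R_\eps$ is the convolution of $\zeta_\eps$ with a fixed smooth,
compactly supported kernel, so it converges with all its derivatives. It is
standard that $\Phi_\eps(0)$ converges in probability in $\CC^\eta$. Neither
limit depends on $\rho$. It therefore suffices to show that $w_\eps$ converges in
probability in $\CC([0,T],\CC^{2-\bar\beta})$ to a limit that does not depend on
$\rho$.

We use the causal mollifier $\varrho(t,x)=\rho(t-1,x)$, for which
$\zeta_\eps(t)=(\varrho_\eps*\zeta)(t+\eps^2)$. Then
\[
\Psi_\eps(t)=P_t(u_0-Y_\eps)+X_{-1}(t+\eps^2),\qquad Y_\eps=X_{-1}(\eps^2).
\]
As for $\Phi_\eps(0)$, the moments of $|Y_\eps|_{\CC^\eta}$ are bounded uniformly
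in $\eps$. By Lemma~\ref{l:const}, $\lambda_\eps:=C_\eps/c$ has a limit
$\lambda_0$ that does not depend on $\rho$. We take $\Lambda>2\lambda_0$ and
$\eps$ so small that $2\lambda_\eps\le\Lambda$, and we choose
$\alpha\in(\gamma,\theta)$ with $2\alpha>2-\bar\beta$.

\emph{Step 2: uniform bounds.} Let $h=T/N$ be small. For $0\le k<N$ put
$s_k=\eps^2+kh$ and $I_k=[s_k,s_k+h]$. On $I_k$, the function
$r\mapsto w_\eps(r-\eps^2)-P_{r-s_k}w_\eps(kh)$ solves \eqref{e:w} with prefactor
$c\lambda_\eps$ and $u=\phi_k+X_{s_k}$, where
\[
\phi_k(r)=P_{r-\eps^2}(u_0-Y_\eps)+X_{-1,s_k}(r)+P_{r-s_k}w_\eps(kh).
\]
This background is real and $\CF_{s_k}$-measurable. The seminorm
$[\,\cdot\,]_{I_k}$ of its first term is at most
$Ch^{\gamma+\eta/2}|u_0-Y_\eps|_{\CC^\eta}$, and $\gamma+\eta/2>0$. The second
term is controlled by Lemma~\ref{l:gauss}(ii). So outside an event of probability
$O(h)$, these two terms contribute at most $\frac12$ to $[\phi_k]_{I_k}$, for all
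$k$ at once.

Suppose that \eqref{e:good} holds on $I_0,\dots,I_{k-1}$. Then
$w_\eps(kh)=\sum_{i<k}P_{(k-1-i)h}f_i$ with $|f_i|_\infty\le h^\alpha$. Since
$|\nabla^2P_\tau f|_\infty\lesssim\tau^{-1}|f|_\infty$,
\[
[P_{\cdot-s_k}w_\eps(kh)]_{I_k}\lesssim h^{\gamma+\alpha}\sum_{j=1}^N\frac1j ,
\]
which is at most $\frac12$ for small $h$. Hence $[\phi_k]_{I_k}\le1$, and
Proposition~\ref{p:sum} applies on $I_k$, conditionally on $\CF_{s_k}$. By
induction we obtain an event $\Omega_\eps$, whose complement has probability
$O(h)+Nh^2=O(h)$, on which $[\phi_k]_{I_k}\le1$ and \eqref{e:good} hold for all
$k$.

Extend $w_\eps$ by zero to negative times. On $\Omega_\eps$, \eqref{e:chain}
gives
\begin{equation}\label{e:holder}
|w_\eps(t)-P_{\tau}w_\eps(t-\tau)|_\infty\le C\tau^\alpha,
\qquad t\le T,\quad0\le\tau\le h,
\end{equation}
with $C$ not depending on $h$. With $\tau_j=2^{-j}h$ we can write
\[
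w_\eps(t)=P_hw_\eps(t-h)+\sum_{j\ge1}
P_{\tau_j}\big(w_\eps(t-\tau_j)-P_{\tau_j}w_\eps(t-2\tau_j)\big).
\]
Since $|P_\tau f|_{\CC^{2a}}\lesssim\tau^{-a}|f|_\infty$, it follows that
$\sup_{t\le T}|w_\eps(t)|_{\CC^{2a}}$ is bounded on $\Omega_\eps$, uniformly in
$\eps$, for every $a\in(0,\alpha)$. As $h$ is arbitrary, these norms are tight.
By interpolation it now suffices to prove convergence in the supremum norm.

\emph{Step 3: convergence.} Consider a second approximation $(\rho',\eps')$,
whose objects carry a prime, and let $\eps,\eps'\to0$ independently, with $h$
fixed. We claim that, for every $k\le N$,
\begin{equation}\label{e:claim}
\mathbf 1_{\Omega_\eps\cap\Omega'_{\eps'}}\,|w_\eps(kh)-w'_{\eps'}(kh)|_\infty\to0
\qquad\text{in probability.}
\end{equation}
This is trivial for $k=0$; assume it for some $k<N$. On $\Omega_\eps$,
\[
w_\eps(kh+h)=P_hw_\eps(kh)+\sum_{n\ge1}\lambda_\eps^nW^n_{I_k}(\phi_k),
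\]
and the $n$-th term is bounded by $2^{-n}$. We may therefore treat each $n$
separately. Fix one pair $(\bar\varrho,\bar\eps)$ for both approximations. By
\eqref{e:mom2}, applied conditionally on the event $\{[\phi_k]_{I_k}\le1\}$, we
can replace $W^n_{I_k}$ by $\bar W^n_{I_k}$ at the cost of an error
$O(\bar\eps^{\,\delta_n})$ in $L^2(\Omega)$. After a shift in time,
\begin{gather*}
\bar W^n_{I_k}(\phi_k)=\bar c^{\,n}\,V^n_{[kh,kh+h]}\big(g_\eps+P_{\cdot-kh}w_\eps(kh)\big),\\
g_\eps(r)=P_r(u_0-Y_\eps)+(X_{-1,s_k}+\bar X_{s_k})(r+\eps^2).
\end{gather*}
For fixed $r>kh$ and $x$, the Gaussian variable $g_\eps(r,x)$ converges in
$L^2(\Omega)$ to a limit that does not depend on $\rho$, because its kernel
converges in $L^2$. By dominated convergence,
$d_{[kh,kh+h]}(g_\eps,g'_{\eps'})\to0$ in probability. The last bound of
Lemma~\ref{l:V} and \eqref{e:claim} now show that the two terms of order $n$
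become close. Letting $\bar\eps\to0$ gives \eqref{e:claim} for $k+1$.

Combining \eqref{e:claim} with \eqref{e:holder}, we find
\[
\limsup_{\eps,\eps'\to0}\mathbf P\Big(\sup_{t\le T}|w_\eps(t)-w'_{\eps'}(t)|_\infty
>3Ch^\alpha\Big)\lesssim h .
\]
Since $h$ is arbitrarily small, $w_\eps$ is Cauchy in probability and its limit
does not depend on $\rho$.
\end{proof}

\section{Charge and parity cancellations}\label{s:charge}

We turn to Theorem~\ref{t:moments}. At first we allow a loss of an arbitrarily
small power of $\eps$; this loss is removed at the very end. For a random
variable $Y$ depending on a background $\phi$, we write $Y\preceq B$ if for all
$p$ and $\kappa>0$ there are $C$ and $m$ such that
\[
\|Y\|_p\le C\eps^{-\kappa}\CN(\phi)^mB,
\]
uniformly in $\eps$, in $\phi$, and in the intervals involved. For a random
function on $\T^2$ this is understood at each point, uniformly in the point. We
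call $Y$ \emph{negligible} if $Y\preceq\eps^M$ for every $M$. On intervals of
length at least $\eps^2$, all our bounds $B$ are at least a fixed power of
$\eps$, so polynomially many negligible terms may be dropped. Set
\[
L=|\log\eps|^{2/3}.
\]
Then $e^{CL}\preceq1$ for every $C$, while $e^{-L^2/C}$ is negligible. We shall
use the following two facts repeatedly.

\emph{Conditioning.} If $s\le s_J$, a bound $\preceq B$ for all backgrounds on
$J$ persists when $\phi$ is replaced by $\phi+X_{s,s_J}$. Indeed,
$\CN_J(\phi+X_{s,s_J})\le\CN_J(\phi)(1+[X_{s,s_J}]_J)$, and the last factor has
bounded moments by Lemma~\ref{l:gauss}(ii).

\emph{Locality.} Let $F$ be an $n$-point functional on $J$. By \eqref{e:tail},
changing $u$ at distance more than $L|J|^{1/2}$ from $x$ changes $c^nF(u)(x)$ by
a negligible amount, provided that the imaginary parts involved are
$O(|\Im\phi|_\infty+|\log\eps|)$.

The next proposition is the only place where cancellations beyond Wick ordering
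are used.

\begin{proposition}\label{p:mean}
Let $F$ be an $n$-point functional on $J$, with $h=|J|\ge\eps^2$. Suppose that
$c^nF(\phi+X_{s_J})\preceq B$ for all backgrounds $\phi$ on $J$. Let $r\le s_J$
with $\ell=t_J-r\le1$. Then, for all backgrounds $\phi$ on $[r,t_J]$,
\[
\E\,c^nF(\phi+X_r)\preceq B\,h^{-\gamma}(h/\ell)^{1-\theta}.
\]
\end{proposition}

\begin{proof}
If $\ell<2h$ this follows by conditioning, so let $\ell\ge2h$. Fix $x$, and put
$z_0=(t_J,x)$ and $Z=X_{r,s_J}$. Let $R=L\sqrt h$, and let $\chi$ be a smooth
function on $\T^2$ with values in $[0,1]$, equal to $1$ for $|y-x|\le R$ and to
$0$ for $|y-x|\ge2R$, such that $|\nabla^k\chi|\lesssim R^{-k}$.

Write $F=\sum_{|q|\le n}F_q$, where $F_q$ collects the terms of \eqref{e:rep}
with total charge $\sum_j\sigma_j=q$. Equivalently,
\[
F_q(u)=\frac\beta{2\pi}\int_0^{2\pi/\beta}e^{-i\beta qa}F(u+a)\,da .
\]
So each $F_q$ satisfies the bound assumed for $F$, and $F_0$ satisfies
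\eqref{e:sym}.

\emph{The charged terms.} For $z\in J\times\T^2$, let
$\Gamma(z)=\E Z(z)Z(z_0)$ and $g=\Gamma-\Gamma(z_0)$. If $\sum_j\sigma_j=q$, then
\[
\operatorname{Var}\sum_j\sigma_jZ(z_j)=q^2\Gamma(z_0)+2q\sum_j\sigma_jg(z_j)
+\operatorname{Var}\sum_j\sigma_j\big(Z(z_j)-Z(z_0)\big).
\]
Inserting this into \eqref{e:rep}, and using the independence of $Z$ and
$X_{s_J}$, we obtain
\begin{equation}\label{e:shift}
\E F_q(\phi+X_r)=e^{-\beta^2q^2\Gamma(z_0)/2}\;
\E F_q\big(\phi+Z-Z(z_0)+i\beta qg+X_{s_J}\big).
\end{equation}
By Lemma~\ref{l:gauss}(i), $\Gamma(z_0)=\frac1{4\pi}\log(\ell/h)+O(1)$. For
$q\ne0$ the prefactor is therefore $O((h/\ell)^{1-\theta})$.

By Lemma~\ref{l:gauss}(iv), $|g|\lesssim|\log\eps|$ and $\|\chi g\|_J\lesssim L$.
When evaluating \eqref{e:shift} at $x$, we may thus replace $g$ by $\chi g$, by
locality. The resulting background is $\CF_{s_J}$-measurable, and its weight
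$\CN_J$ is at most $\CN(\phi)(1+[Z]_J)e^{CL}$. Hence
\[
\E\,c^nF_q(\phi+X_r)(x)\preceq B\,(h/\ell)^{1-\theta}\qquad(q\ne0).
\]

\emph{The neutral term.} Let $M(\phi)=\E\,c^nF_0(\phi+X_r)(x)$. By conditioning,
$M(\phi)\preceq B$ for all backgrounds on $J$. Adding a constant to $\phi$ does
not change $M$. The law of $X_r$ is invariant under a change of sign and under
$\iota_x$, so that $M(-\phi)=-M(\phi)$ and $M(\phi\circ\iota_x)=M(\phi)$. It
follows that $M$ vanishes on $\phi_o=\frac12(\phi-\phi\circ\iota_x)$.

Write $\phi=\phi(z_0)+\phi_o+\psi$. Then $\psi$ is even about $x$ and
$\psi(z_0)=0$. On $J$ we have
$|\partial_t\psi|+|\nabla^2\psi|\lesssim b:=\ell^{-1-\gamma}[\phi]_{[r,t_J]}$.
Since $\nabla\psi(t,x)=0$, Taylor's formula gives
$|\nabla\psi(t,y)|\lesssim b|y-x|$ and $|\psi(t,y)|\lesssim b(h+|y-x|^2)$.
Therefore
\[
\|\chi\psi\|_J\lesssim L^2hb,\qquad
\CN_J(\phi_o+a\chi\psi)\lesssim\CN(\phi)^3\quad(0\le a\le1).
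\]
By locality, $M(\phi)=M(\phi_o+\psi)$ differs negligibly from
\[
M(\phi_o+\chi\psi)-M(\phi_o)=\int_0^1DM(\phi_o+a\chi\psi)[\chi\psi]\,da .
\]
By \eqref{e:cauchy} this is $\preceq Bh\ell^{-1-\gamma}\le Bh^{-\gamma}(h/\ell)$,
which completes the proof.
\end{proof}

\section{Multiscale expansion}\label{s:sewing}

We now sum local functionals over the dyadic subintervals of a given length.
Throughout this section $\phi$ is a background on $I=[s,t]$, and
$h=2^{-j}|I|\ge\eps^2$. For each dyadic $J\subset I$ of length $h$ we are given
an $n$-point functional $F_J$ on $J$. For dyadic $Q\subset I$ with $|Q|\ge h$,
put
\[
S_Q=c^n\sum_{J\subset Q}P_{t_Q-t_J}F_J(\phi+X_s),\qquad A_Q=\E_{s_Q}S_Q .
\]

\begin{proposition}\label{p:sewing}
Suppose that $S_J\preceq Bh^\theta$ for all $J$ and $A_Q\preceq B|Q|^\theta$ for
all $Q$. Then, for every dyadic length $\ell\in[h,|I|]$,
\[
S_I-\sum_{|Q|=\ell}P_{t-t_Q}A_Q\preceq B\ell^\theta .
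\]
In particular, $S_I\preceq B|I|^\theta$.
\end{proposition}

\begin{proof}
Set $D_J=S_J-A_J$ when $|J|=h$. For $|Q|>h$ set
\[
D_Q=P_{|Q|/2}A_{Q_-}+A_{Q_+}-A_Q=(\E_{s_{Q_+}}-\E_{s_Q})S_{Q_+}.
\]
In both cases $D_Q$ is $\CF_{t_Q}$-measurable, $\E_{s_Q}D_Q=0$, and
$D_Q\preceq B|Q|^\theta$. The quantity to be estimated is the telescoping sum
$\sum_{h\le|Q|\le\ell}P_{t-t_Q}D_Q$. We claim that
\begin{equation}\label{e:decor}
P_\tau D_Q\preceq B|Q|^\theta\,\big(|Q|/\tau\big)^{1/2},\qquad|Q|\le\tau\le1 .
\end{equation}
Given this, Burkholder's inequality bounds the sum over all $Q$ of a fixed length
$\ell'$ by $B\ell'^{\,\theta}(1+\sum_{k\le\eps^{-2}}1/k)^{1/2}\preceq
B\ell'^{\,\theta}$. Summing over dyadic $\ell'\le\ell$ then proves the
proposition.

To prove \eqref{e:decor}, let $R=L|Q|^{1/2}$. If $R\ge\frac16$ the claim follows
from $D_Q\preceq B|Q|^\theta$. Otherwise, tile $\T^2$ by $(3k)^2$ equal squares
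$\mathsf b$ whose side lies in $[R,2R]$. Let $\mathsf b^*$ be the union of
$\mathsf b$ and its eight neighbours, and let $\CG_{\mathsf b}$ be generated by
$\CF_{s_Q}$ and the noise in $Q\times\mathsf b^*$.

Fix $y\in\mathsf b$ and delete the noise in $Q\times(\T^2\setminus\mathsf b^*)$.
By \eqref{e:G}, this changes $X_s$ at any point of $Q\times\T^2$ within spatial
distance $R/2$ of $y$ by a Gaussian variable of negligible variance. By
\eqref{e:rep} and \eqref{e:tail}, it changes $S_{Q_+}(y)$, or $S_Q(y)$ if
$|Q|=h$, by a negligible amount. The operators $\E_r$ with $r\in Q$ preserve
$\CG_{\mathsf b}$-measurability, because white noise is independent on disjoint
sets. So $D_Q(y)$ differs negligibly from a $\CG_{\mathsf b}$-measurable
variable, and hence from $\E(D_Q(y)\mid\CG_{\mathsf b})$. Up to a negligible
error, we therefore have
\[
P_\tau D_Q(x)=\sum_{\mathsf b}Y_{\mathsf b},\qquad
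Y_{\mathsf b}=\E\Big(\int_{\mathsf b}P_\tau(x-y)D_Q(y)\,dy\;\Big|\;\CG_{\mathsf b}\Big).
\]
The squares fall into nine classes such that, within each class, the sets
$\mathsf b^*$ do not overlap. Within a class, the $Y_{\mathsf b}$ are independent
and centred given $\CF_{s_Q}$, so they are martingale differences. Put
$\pi_{\mathsf b}=\int_{\mathsf b}P_\tau(x-y)\,dy$. Then
$\sum\pi_{\mathsf b}=1$ and $\pi_{\mathsf b}\lesssim R^2/\tau$, and Burkholder's
inequality gives
\[
\Big\|\sum_{\mathsf b}Y_{\mathsf b}\Big\|_p\lesssim
\sup_y\|D_Q(y)\|_p\Big(\sum_{\mathsf b}\pi_{\mathsf b}^2\Big)^{1/2}
\lesssim\sup_y\|D_Q(y)\|_p\,\frac R{\sqrt\tau}.
\]
This is \eqref{e:decor}.
\end{proof}

\begin{corollary}\label{c:level}
Suppose that $c^nF_J(\phi+X_{s_J})\preceq B$ for all $J$ and all backgrounds on
$J$. Then $S_I\preceq B\,h^{-\gamma}(|I|/h)^\theta$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{p:mean} to the $k$-th interval $J$ in $Q$, with $r=s_Q$
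and the background $\phi+X_{s,s_Q}$. This gives
\[
A_Q\preceq Bh^{-\gamma}\sum_{k\le|Q|/h}k^{\theta-1}\lesssim Bh^{-\gamma}(|Q|/h)^\theta .
\]
Now use Proposition~\ref{p:sewing} with $Bh^{-\gamma-\theta}$ in place of $B$.
\end{proof}

\section{Estimating the moments}\label{s:moments}

\subsection{Induction on the order}

In this subsection the two causal mollifiers $\varrho$ and $\bar\varrho$ are
taken at the same scale $\eps$. When two backgrounds occur, the weight in
$\preceq$ is $\CN(\phi)+\CN(\bar\phi)$.

\begin{proposition}\label{p:loss}
For every $n\ge1$ there is $\delta\in(0,1]$ such that, with
$\omega=\eps+d_I(\phi,\bar\phi)$,
\begin{align}
|W^n_I(\phi)|_\infty&\preceq|I|^{e_n},\label{e:A}\\
|W^n_I(\phi)-\bar W^n_I(\bar\phi)|_\infty&\preceq\omega^\delta .\label{e:B}
\end{align}
\end{proposition}

\begin{proof}
Since $c\asymp\eps^{2\theta-2}$, Lemma~\ref{l:V} gives
\begin{equation}\label{e:trivial}
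|W^n_I(\phi)|_\infty\preceq(c|I|)^n\lesssim|I|^{n\theta}
\qquad\text{if }|I|\le2\eps^2 .
\end{equation}
This implies both claims for such intervals. So let $I=[s,t]$ be longer, and let
$h_*\in[\eps^2,2\eps^2)$ be the length of one generation of its dyadic
subintervals.

It is enough to prove both bounds at each point $x$. Indeed, by Lemma~\ref{l:V}
the gradient of $W^n_I(\phi)$ is at most $Cc^n\CN(\phi)^{n\beta}$. The supremum
can thus be taken over a grid with polynomially many points in $1/\eps$, and this
costs a factor $\eps^{-C/p}$ in $L^p$. We also note that, by
Lemma~\ref{l:gauss}(iii), every $J\subset I$ satisfies
\begin{equation}\label{e:dJ}
\eps+d_J(\phi+X_{s,s_J},\,\bar\phi+\bar X_{s,s_J})\preceq\omega^{1/2}.
\end{equation}

\emph{The first order.} Since $U^1=0$, we have $W^1_I(\phi)=S_I$ with $h=h_*$ and
$F_J=V^1_J$. The conditional means are explicit:
\[
A_Q=\int_Qc(r-s_Q)\,P_{t_Q-r}\sin\big(\beta(\phi+X_{s,s_Q})(r)\big)\,dr
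\preceq|Q|^\theta .
\]
So \eqref{e:A} follows from \eqref{e:trivial} and Proposition~\ref{p:sewing}.

To compare $A_Q$ with $\bar A_Q$, split the integral at $r-s_Q=a:=\omega^{1/4}$.
By Lemma~\ref{l:gauss}(i), \eqref{e:L3} and \eqref{e:dJ},
\[
A_Q-\bar A_Q\preceq a^\theta+\eps a^{-1/2}+a^{-1}\omega^{1/2}\lesssim\omega^{\theta/4}.
\]
If $|I|\le\omega^{\theta/8}$, then \eqref{e:B} follows from \eqref{e:A}.
Otherwise, apply Proposition~\ref{p:sewing} to both approximations, with
$\ell\asymp\omega^{\theta/8}$. Their difference is then
$\preceq\ell^{-1}\omega^{\theta/4}+\ell^\theta\lesssim\omega^{\theta^2/8}$.

\emph{Higher orders.} Let $n\ge2$, and assume both bounds for all smaller orders.
Let $J$ be an interval with midpoint $r$, and let $\phi$ be a background on $J$.
By \eqref{e:defect}, $c^nU^n_J(\phi+X_{s_J})$ is a finite linear combination of
the terms
\begin{equation}\label{e:terms}
D^kW^{n_0}_{J_+}(\phi+X_{s_J,r})
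\big[P_{\cdot-r}W^{n_1}_{J_-}(\phi),\dots,P_{\cdot-r}W^{n_k}_{J_-}(\phi)\big],
\qquad k\ge1,\quad\sum_{i=0}^kn_i=n .
\end{equation}
The background and the directions are $\CF_r$-measurable. We condition on $\CF_r$
and use \eqref{e:A}, \eqref{e:cauchy}, \eqref{e:norms} and H\"older's inequality.
Since $\sum_ie_{n_i}=e_n+k\gamma$, this gives
\begin{equation}\label{e:U}
c^nU^n_J(\phi+X_{s_J})\preceq|J|^{e_n+\gamma}.
\end{equation}
As $n\theta\ge e_n+\gamma$, \eqref{e:trivial} shows that $V^n_J$ obeys the same
bound when $|J|=h_*$.

Iterating the definition of the defect, we have
\[
W^n_I(\phi)=\sum_{h_*\le h\le|I|}S^{(h)},\qquad
S^{(h)}=c^n\sum_{|J|=h}P_{t-t_J}F_J(\phi+X_s),
\]
where $h$ runs over dyadic lengths, $F_J=U^n_J$ for $h>h_*$, and $F_J=V^n_J$ for
$h=h_*$. By \eqref{e:U} and Corollary~\ref{c:level},
\begin{equation}\label{e:level}
S^{(h)}\preceq h^{e_n-\theta}|I|^\theta .
\end{equation}
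Since $e_n-\theta=(n-1)(\theta-\gamma)>0$, summing over $h$ proves \eqref{e:A}.

For \eqref{e:B}, compare each term \eqref{e:terms} with its barred counterpart,
changing the map and then the directions one at a time. The distance $d$ is
unaffected by adding the same function to both backgrounds, so Cauchy's formula
applies to \eqref{e:B} just as it does to \eqref{e:A}. By the induction
hypothesis and \eqref{e:dJ}, there is therefore $\delta'\in(0,\frac12]$ such that
\[
c^nU^n_J(\phi+X_s)-\bar c^{\,n}U^n_J(\bar\phi+\bar X_s)\preceq\omega^{\delta'}
\qquad\text{for all dyadic }J\subset I .
\]
Let $\ell=\omega^{\delta'/2}$, and note that $\ell\ge h_*$. We use this bound for
the $O(1/\ell)$ intervals longer than $\ell$, and \eqref{e:level} for the lengths
$h\le\ell$. The left-hand side of \eqref{e:B} is then
$\preceq\ell^{-1}\omega^{\delta'}+\ell^{\theta-\gamma}$, which is a positive
power of $\omega$.
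\end{proof}

\subsection{Proof of Theorem~\ref{t:moments}}

Take $\delta$ from Proposition~\ref{p:loss} and set $\delta_n=\delta/2$. For
$a\in[\frac12,1]$ the functions $\varrho_a$ are causal mollifiers with uniformly
bounded derivatives, and $(\varrho_a)_\eps=\varrho_{a\eps}$. So \eqref{e:B}, with
$\bar\phi=\phi$, shows that passing from scale $\eps$ to scale $a\eps$, or from
$\bar\varrho$ to $\varrho$ at scale $\eps$, changes $W^n_I(\phi)$ by at most
$C\CN(\phi)^m\eps^{\delta_n}$ in $L^p(\Omega;L^\infty)$. Summing a geometric
series gives \eqref{e:mom2}.

For \eqref{e:mom1}, let $\bar\eps=\frac14|I|^{e_n/\delta_n}$. If
$\eps\ge\bar\eps$, an arbitrarily small power of $1/\eps$ is bounded by an
arbitrarily small power of $1/|I|$, and \eqref{e:A} gives the claim. If
$\eps<\bar\eps$, combine the claim at scale $\bar\eps$ with \eqref{e:mom2}.
\qed

\appendix

\section{Additional lemmas}

Let $|k|$ be the parabolic degree of a multi-index, in which time derivatives
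count twice. For $0<\tau\le T+2$, the usual heat kernel bounds give
\begin{equation}\label{e:G}
|\partial^kG(\tau,x)|\lesssim(\tau+\eps^2)^{-1-|k|/2}\,e^{-|x|^2/(C(\tau+\eps^2))},
\qquad\|G(\tau)-P_\tau\|_{L^2}\lesssim\eps/\tau .
\end{equation}
For $\tau\le4\eps^2$ these follow from the size and support of $\varrho_\eps$.
For larger $\tau$ one puts the derivatives on $P$, and uses the mean value
theorem for the second bound.

\begin{lemma}\label{l:gauss}
Let $\varrho,\bar\varrho$ be causal mollifiers, both taken at scale $\eps$.
\begin{enumerate}
\item[(i)] For $0\le a\le b\le1$,
$\int_a^b\|G(\tau)\|_{L^2}^2\,d\tau=\frac1{4\pi}\log\frac{b+\eps^2}{a+\eps^2}+O(1)$.
Moreover, $c(\tau)\asymp(\tau+\eps^2)^{\theta-1}$ and
$|c(\tau)-\bar c(\tau)|\lesssim\eps\tau^{\theta-3/2}$.
\item[(ii)] If $-1\le s\le s_J$ and $p>3\vee\gamma^{-1}$, then
$\|[X_{s,s_J}]_J\|_p\lesssim|J|^{\gamma-1/p}$.
\item[(iii)] If $-1\le s\le s_J$, then
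$\|d_J(X_{s,s_J},\bar X_{s,s_J})\|_p\lesssim\eps^{2/3}$.
\item[(iv)] In the setting of Proposition~\ref{p:mean}, $|g|\lesssim|\log\eps|$
and $\|\chi g\|_J\lesssim L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The times $\tau\le\eps^2$ contribute $O(1)$. By \eqref{e:G} one has
$\|G(\tau)\|_{L^2}^2=\|P_\tau\|_{L^2}^2+O(\eps\tau^{-3/2})$, and
$\|P_\tau\|_{L^2}^2=P_{2\tau}(0)=\frac1{4\pi\tau}+O(1)$. This gives the first two
claims. It also gives $|\log c(\tau)-\log\bar c(\tau)|\lesssim\eps\tau^{-1/2}$,
and hence the third.

(ii) For $|k|\ge1$, the variance of $\partial^kX_{s,s_J}(s_J+\tau,x)$ is at most
$C\int_\tau^\infty\sigma^{-1-|k|}d\sigma\lesssim\tau^{-|k|}$. Cover the slab
$(s_J+[\tau/2,\tau])\times\T^2$ by $O(1/\tau)$ parabolic cubes of side
$\sqrt\tau$, and apply the rescaled embedding $W^{1,p}\subset L^\infty$ on each
of them. The supremum over the slab of
$|\partial_tX_{s,s_J}|+|\nabla^2X_{s,s_J}|$ then has $L^p$ norm
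$O(\tau^{-1-1/p})$. Multiply by $\tau^{1+\gamma}$ and sum over $\tau=2^{-j}|J|$.

(iii) By \eqref{e:G}, the variance of $(X_{s,s_J}-\bar X_{s,s_J})(s_J+\tau,x)$ is
$O(\eps^2/\tau)$. For $p\ge3$, Minkowski's inequality bounds the cube of the norm
in question by $C\int_0^11\wedge(\eps^3\tau^{-3/2})\,d\tau\lesssim\eps^2$.

(iv) For $(t,y)\in J\times\T^2$,
\[
\Gamma(t,y)=\int_r^{s_J}\big\langle G(t-t',y-\cdot),\,G(t_J-t',x-\cdot)\big\rangle\,dt' ,
\]
and $t_J-t'\ge h$ in this integral. Move the spatial derivatives onto the second
factor and bound it in $L^\infty$, while the first factor is bounded in $L^1$.
This gives $|\Gamma|\lesssim|\log\eps|$, $|\nabla\Gamma|\lesssim h^{-1/2}$ and
$|\nabla^2\Gamma|\lesssim h^{-1}$. Since
$\partial_tG=\frac12\Delta G+\varrho_\eps$ and $\varrho_\eps$ is bounded in
$L^1(\R\times\T^2)$, also $|\partial_t\Gamma|\lesssim h^{-1}$. Thus
$|g|\lesssim L$ on the support of $\chi$, and the claim follows from the product
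rule.
\end{proof}

\begin{lemma}\label{l:const}
Let $\varrho(t,x)=\rho(t-1,x)$. As $\eps\to0$, the ratio $C_\eps/c$ converges to
a limit that does not depend on $\rho$.
\end{lemma}

\begin{proof}
Periodise $K$ in space. Then $H=K-P$ is smooth on $\R\times\T^2$ and vanishes at
negative times. With $H_\eps=H*\varrho_\eps$,
\[
\frac2{\beta^2}\log\frac{C_\eps}c
=\int_0^1\big(2\langle G(\tau),H_\eps(\tau)\rangle+\|H_\eps(\tau)\|_{L^2}^2\big)\,d\tau
+\int_1^\infty\|(K*\varrho_\eps)(\tau)\|_{L^2}^2\,d\tau .
\]
On $[0,1]\times\T^2$ we have $G\to P$ in $L^1$ and $H_\eps\to H$ uniformly. The
last integral converges to $\int_1^\infty\|K(\tau)\|_{L^2}^2\,d\tau$.
\end{proof}

\end{document}
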